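\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ls}[1]{(\!(#1)\!)}

\newtheorem{main}{Theorem}
\newtheorem{conj}[main]{Conjecture}
\newtheorem{prop}[main]{Proposition}
\newtheorem{lemma}[main]{Lemma}
\newtheorem{cor}[main]{Corollary}
\newtheorem{defi}[main]{Definition}

\title{Acyclicity at infinity, $\ell^2$-Betti numbers and coned-off manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For free cocompact actions of virtually special groups, we show that the
vanishing of compactly supported cohomology modulo $2$ up to degree $2j$ forces
the vanishing of the $\ell^2$-Betti numbers up to degree $j$. No duality is
assumed. We deduce, for these groups and in every dimension, a conjecture of
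Davis and Okun on aspherical pseudomanifolds. We also obtain a criterion for
virtual algebraic fibring of cubulated hyperbolic groups which involves only the
topology of the boundary.
\end{abstract}

\section{Introduction}

Our main result is a vanishing theorem for $\ell^2$-Betti numbers.

\begin{main}\label{main}
Let $G$ be a finitely generated, virtually residually torsion-free nilpotent
group acting freely and cocompactly on a simplicial complex $Y$, and let
$j\ge 0$. If $H^i_c(Y;\F_2)=0$ for all $i\le 2j$, then $b_i^{(2)}(Y;G)=0$ for
all $i\le j$.
\end{main}

The hypothesis on $G$ holds for all finitely generated virtually special groups,
since these virtually embed in right-angled Artin groups \cite{HW,DK}. It holds
in particular for right-angled Coxeter groups and for cubulated hyperbolic groups
\cite{Ag13}. The bound $2j$ cannot be lowered, as the universal cover of a
product of $j$ closed hyperbolic surfaces shows. We first place the theorem in
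context and give its applications, and then outline the proof.

The Singer conjecture predicts that the $\ell^2$-Betti numbers of a closed
aspherical manifold vanish outside the middle degree; see \cite[Ch.~11]{Lu} for
the classical cases. Davis and Okun \cite{DO} verified it for right-angled
Coxeter groups up to dimension $4$. Two recent preprints go much further. The
conjecture is proved in dimension $4$ in \cite{OAI}. In \cite{SV} it is proved in
all dimensions for aspherical complexes which satisfy Poincar\'e duality over
$\F_2$ and have virtually residually torsion-free nilpotent fundamental group.
The latter is the result closest to ours. In contrast, the modulo $p$ version of
the conjecture fails for odd primes $p$, by work of Avramidi, Okun and Schreve
\cite{AOS}.

All these results concern spaces with Poincar\'e duality, a property which is
usually lost when boundary components of a manifold are coned off. By a
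\emph{closed $n$-pseudomanifold with isolated singularities} we mean a finite
connected simplicial complex $P$ with a set $S$ of vertices such that $P-S$ is a
topological $n$-manifold without boundary. We write $L_v$ for the link of
$v\in S$. Davis and Okun proposed the following statement
\cite[Conjecture 0.6]{DO}. We use the formulation of Jankiewicz and Schreve
\cite{JS}, who show that such spaces can be very wild already in dimension $3$.

\begin{conj}\label{conj}
If $P$ is a closed aspherical $n$-pseudomanifold with isolated singularities,
then $b_i^{(2)}(P)=0$ for all $i>\lceil n/2\rceil$.
\end{conj}

Here $b_i^{(2)}(P)$ refers to the universal cover. We prove the conjecture for
the groups of Theorem~\ref{main}, and we also compute the Betti numbers below the
middle. Let $\widetilde\beta_i$ denote reduced rational Betti numbers.

\begin{main}\label{pseudo}
Let $P$ be a closed aspherical $n$-pseudomanifold with isolated singularities,
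$n\ge 2$, whose fundamental group is virtually residually torsion-free nilpotent.
Then:
\begin{enumerate}
\item $b_i^{(2)}(P)=0$ for $i>\lceil n/2\rceil$;
\item $b_i^{(2)}(P)=\sum_{v\in S}\widetilde\beta_{i-1}(L_v)$ for $2i\le n-2$.
\end{enumerate}
\end{main}

For even $n$, the links and the Euler characteristic thus determine all the
$\ell^2$-Betti numbers of $P$. The theorem covers every right-angled Coxeter
group whose nerve is a closed manifold, and it has a version for singular sets of
any dimension; see Section~\ref{sec:cones}. We do not settle
Conjecture~\ref{conj} for arbitrary fundamental groups. In that generality it
contains the Singer conjecture in even dimensions.

Theorem~\ref{main} also applies to groups which have nothing to do with
manifolds.

\begin{cor}\label{groups}
Let $G$ be a virtually residually torsion-free nilpotent group of type
$\mathscr F_{2j+1}$. If $H^i(G;\F_2G)=0$ for all $i\le 2j$, then $b_i^{(2)}(G)=0$
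for all $i\le j$. In particular, if $G$ is a finitely presented duality group of
dimension $d$, then $b_i^{(2)}(G)=0$ for all $i<d/2$.
\end{cor}

It is known that algebraic fibring constrains the cohomology of a group at
infinity; see for instance \cite{FIK}. Together with the fibring theorems of
Kielak \cite{Ki} and Fisher \cite{Fi}, Corollary~\ref{groups} gives an
implication in the other direction.

\begin{cor}\label{fibring}
Let $G$ be an infinite cubulated hyperbolic group and let $j\ge1$. Suppose that
the reduced \v Cech cohomology of $\partial G$ with coefficients in $\F_2$
vanishes in all degrees $\le 2j-1$. Then a finite index subgroup of $G$ maps onto
$\Z$ with kernel of type ${\rm FP}_j(\Q)$. In particular, if $\partial G$ is
connected and $\check H^1(\partial G;\F_2)=0$, then $G$ virtually maps onto $\Z$
with finitely generated kernel.
\end{cor}

We now outline the proof of Theorem~\ref{main}. Let $k$ be a field and let $G$ be
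finitely generated and residually torsion-free nilpotent. The group algebra $kG$
generates a division ring $D$ inside a ring of Malcev--Neumann series. We let $G$
act on
\[
V=D\otimes_k D
\]
by $g(x\otimes y)=gx\otimes gy$. The module $D$ is not flat in general, since it
detects $\ell^2$-Betti numbers in positive degrees. Our main algebraic result
says that its tensor square always is.

\begin{main}\label{flat}
The $kG$-module $V$ is flat.
\end{main}

It follows that the cohomology of $X=Y/G$ with coefficients in $V$ is obtained
from $H_c^*(Y;k)$ by a tensor product. To return from $V$ to $D$ we square
cocycles. This step requires characteristic $2$ and accounts for the factor $2$
in the degrees.

\begin{main}\label{square}
Let $k=\F_2$ and let $Y\to X$ be a regular $G$-covering of a finite simplicial
complex. If $H^i(X;V)=0$ for all $i\le 2j$, then $H^i(X;D)=0$ for all $i\le j$.
\end{main}

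The idea of combining an acyclicity statement for division rings with a diagonal
argument over $\F_2$ is due to \cite{SV}, where a Tor-vanishing theorem is
coupled with Poincar\'e duality. Theorem~\ref{square} is our version of that
diagonal argument. For Theorem~\ref{pseudo} it would suffice to know that
$H_i(G;V)=0$ for $i>0$. Flatness is what allows us to do without duality in
Theorem~\ref{main} and in Corollaries~\ref{groups} and~\ref{fibring}. Its proof
uses repeated Laurent expansion, a technique going back to Hughes \cite{Hu} and
also used in \cite{JL}. We do not rely on any statement from \cite{SV}.

\section{Malcev--Neumann series and flatness}\label{sec:flat}

This section contains the proof of Theorem~\ref{flat}. Throughout, $k$ is any
field and $G$ is finitely generated and residually torsion-free nilpotent.

\subsection{The division ring $D$}

By refining the series of isolators of the lower central series, we obtain normal
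subgroups
\[
G=G_0\ge G_1\ge G_2\ge\cdots,\qquad \bigcap_i G_i=1,
\]
such that $G_i/G_{i+1}$ is central in $G/G_{i+1}$, and is infinite cyclic unless
$G_i=1$. Let $t_i\in G_i$ represent a generator. Declaring $g>1$ when
$g\in t_i^aG_{i+1}$ for some $i$ and some $a>0$ defines a bi-invariant total
order on $G$. The quotients $G/G_i$ are ordered in the same way, and the
projections are non-decreasing.

We will use two facts due to Neumann \cite{Ne} about well-ordered subsets $A,B$
of a bi-ordered group.
\begin{itemize}
\item[(N1)] The set $AB$ is well-ordered, and each element can be written as $ab$
with $a\in A$, $b\in B$ in only finitely many ways.
\item[(N2)] If all elements of $A$ are $>1$, then $\bigcup_n A^n$ is
well-ordered, and each element lies in $A^n$ for only finitely many $n$.
\end{itemize}
Consequently, for $H\le G$, the formal series $\sum_{h\in H}x_hh$ with $x_h\in k$
and well-ordered support form a division ring $k\ls H$. Let $D_H$ be the smallest
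division subring of $k\ls H$ containing $kH$, and put $D=D_G$. We write $D_{kG}$
when the field matters. The following facts are known.
\begin{itemize}
\item[(D1)] The ring $D$ is Hughes-free. By Hughes' uniqueness theorem \cite{Hu},
it is therefore independent of the bi-invariant order, up to an isomorphism
fixing $kG$. Since inversion reverses the order, $g\mapsto g^{-1}$ extends to an
anti-automorphism $x\mapsto x^*$ of $D$.
\item[(D2)] The ring $D_{\Q G}$ is isomorphic to the Linnell division ring of $G$
\cite{JL}. Thus the von Neumann rank of a matrix over $\Q G$ is its rank over
$D_{\Q G}$.
\item[(D3)] The ring $D_{\Q G}$ is universal \cite{JZ}: the rank of a matrix over
$\Q G$ in any division ring containing $\Q G$ is at most its rank over
$D_{\Q G}$.
\end{itemize}

\subsection{Supports of the elements of $D$}

\begin{defi}
A subset $A\subset G$ is \emph{sparse} if, for every sequence
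$C_0\supset C_1\supset\cdots$ in which $C_i$ is a coset of $G_i$, the set
$A\cap C_i$ is finite for some $i$.
\end{defi}

Finite sets are sparse. Subsets, finite unions, and left or right translates of
sparse sets are sparse.

\begin{lemma}\label{sparse}
Every element of $D$ has sparse support.
\end{lemma}

\noindent{\it Proof.} It is enough to show that the series with sparse support
form a division subring of $k\ls G$. They are clearly closed under addition.

For products, let $A$ and $B$ be well-ordered and sparse. Suppose that
$C_0\supset C_1\supset\cdots$ are cosets with $AB\cap C_i$ infinite for all $i$.
By (N1) in $G/G_i$, only finitely many pairs $(C',C'')$ of cosets of $G_i$
satisfy $C'C''=C_i$, $A\cap C'\neq\emptyset$ and $B\cap C''\neq\emptyset$. For at
least one of these pairs, the set $(A\cap C')(B\cap C'')$ is infinite. Enlarging
the cosets turns such a pair for $i+1$ into such a pair for $i$. By K\"onig's
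lemma there are descending sequences $(C_i')$ and $(C_i'')$ with
$(A\cap C_i')(B\cap C_i'')$ infinite for all $i$. This is impossible, because
both factors are finite for large $i$. Hence $AB$ is sparse.

For inverses, we may divide by the leading term and consider $1-u$, where
$A=\supp u$ is non-empty, sparse and consists of elements $>1$. The support of
$(1-u)^{-1}=\sum_n u^n$ lies in $\bigcup_nA^n$. Choose $i$ with
$\min A\notin G_i$. The image of $A$ in $G/G_i$ is then well-ordered and consists
of elements $>1$. By (N2), each coset of $G_i$ meets only finitely many of the
sets $A^n$. Each $A^n$ is sparse by the previous paragraph, so their union is
sparse.\hfill$\Box$

\subsection{Series with coefficients in a module}

Let $M$ be a left $kG$-module and let $H\le G$. We denote by $M\ls H$ the space
of formal series $\sum_{h\in H}m_hh$ with $m_h\in M$ and well-ordered support. By
(N1), the rules
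\[
g\cdot(mh)=(gm)\,gh,\qquad (mh)\cdot g=m\,hg\qquad (g,h\in H,\ m\in M)
\]
make $M\ls H$ a bimodule over $k\ls H$. We identify $m\in M$ with the series
$m\,1$. Define the $D_H$-bimodule
\[
\Phi_H(M)=D_H\otimes_{kH}(M\otimes_kD_H),
\]
where $H$ acts diagonally on $M\otimes_kD_H$. Its defining relation is
$xh\otimes m\otimes y=x\otimes hm\otimes hy$, so there is a well-defined map
\[
\mu_H\colon\Phi_H(M)\to M\ls H,\qquad x\otimes m\otimes y\mapsto x\cdot m\cdot y.
\]

\begin{prop}\label{inj}
The map $\mu_G$ is injective for every $M$.
\end{prop}

We first compare two consecutive terms of the chain. Fix $i$ with $G_i\ne1$ and
write $H=G_i$, $K=G_{i+1}$ and $t=t_i$. Conjugation by $t$ induces an
automorphism $\sigma$ of $k\ls K$ which preserves $D_K$. The ring $k\ls H$ is the
ring of twisted Laurent series in $t$ over $k\ls K$. It contains the division
ring $D_K\ls t$, and the latter contains $kH$. Hence each $x\in D_H$ has an
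expansion $x=\sum_{r\ge r_0}x_rt^r$ with $x_r\in D_K$.

\begin{lemma}\label{step}
There are linear maps $c_n\colon\Phi_H(M)\to\Phi_K(M)$, for $n\in\Z$, given by
the finite sums
\begin{equation}\label{coeff}
c_n(x\otimes m\otimes y)=\sum_{r+s=n}x_r\otimes t^rm\otimes\sigma^r(y_s).
\end{equation}
They satisfy $\mu_H(z)=\sum_n\mu_K(c_n(z))\,t^n$. If $c_n(z)=0$ for all $n$, then
$z=0$.
\end{lemma}

\noindent{\it Proof.} Put $E=\Phi_K(M)$. The formula
$\sigma(x\otimes m\otimes y)=\sigma(x)\otimes tm\otimes\sigma(y)$ defines an
automorphism of $E$ compatible with the action of $\sigma$ on $D_K$. The space
$E\ls t$ of Laurent series is then a bimodule over $D_K\ls t$, with the rule
$te=\sigma(e)t$.

Let $R=D_K[t^{\pm1}]\subset D_H$ be the twisted Laurent polynomial ring. It is a
left and right Ore domain containing $kH$, so $D_H$ is its ring of fractions.
Since $R=D_K\otimes_{kK}kH$, we have
\[
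R\otimes_{kH}(M\otimes_kR)
=\bigoplus_{n\in\Z}D_K\otimes_{kK}(M\otimes_kD_Kt^n)=E[t^{\pm1}].
\]
This is an identification of $R$-bimodules, because
$t(x\otimes m\otimes yt^n)=\sigma(x)\otimes tm\otimes\sigma(y)t^{n+1}$. Therefore
\[
\Phi_H(M)=D_H\otimes_RE[t^{\pm1}]\otimes_RD_H .
\]
Multiplication in $E\ls t$ now defines a map $c\colon\Phi_H(M)\to E\ls t$. Its
coefficients $c_n$ are given by \eqref{coeff}. Expanding $x\cdot m\cdot y$ in
powers of $t$ gives the formula for $\mu_H$.

Using common denominators, we can write any $z\in\Phi_H(M)$ as
$p^{-1}\otimes e\otimes q^{-1}$, with $p,q\in R-\{0\}$ and $e\in E[t^{\pm1}]$.
Then $e=p\,c(z)\,q$. So $c(z)=0$ implies $e=0$, and hence $z=0$.\hfill$\Box$

\medskip
\noindent{\it Proof of Proposition \ref{inj}.} Suppose that $z_0\in\Phi_G(M)$ is
non-zero and that $\mu_G(z_0)=0$. As long as $G_i\neq1$, Lemma~\ref{step} lets us
choose $z_{i+1}$ among the non-zero elements $c_n(z_i)$. We obtain non-zero
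elements $z_i\in\Phi_{G_i}(M)$ with $\mu_{G_i}(z_i)=0$.

Fix an expression of $z_0$ as a finite sum of tensors $x\otimes m\otimes y$.
Formula \eqref{coeff} then provides such an expression for each $z_i$. Call the
series $x$ and $y$ occurring in it the \emph{factors of level $i$}. There are
finitely many of them. Each factor of level $i+1$ is obtained from a factor of
level $i$, its \emph{parent}, by restricting to a coset of $G_{i+1}$ and then
translating on the left and on the right.

We claim that, at some level, all factors have finite support. This is clear if
some $G_i$ is trivial. Otherwise, assume that every level contains a factor with
infinite support. The parent of such a factor also has infinite support, so
K\"onig's lemma gives an infinite line of descent consisting of such factors. Let
$d\in D$ be its first term. Undoing the translations, and using that the $G_i$
are normal, we find cosets $C_0\supset C_1\supset\cdots$ such that
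$C_i\cap\supp d$ is infinite for all $i$. This contradicts Lemma~\ref{sparse} and
proves the claim.

At such a level $i$, all factors lie in $kG_i$. The defining relation of
$\Phi_{G_i}(M)$ then allows us to write $z_i=\sum_h1\otimes m_h\otimes h$, a
finite sum over distinct $h\in G_i$. Now $0=\mu_{G_i}(z_i)=\sum_hm_hh$, so all
the $m_h$ vanish and $z_i=0$. This is a contradiction.\hfill$\Box$

\medskip
\noindent{\it Proof of Theorem \ref{flat}.} Regard a right $kG$-module $M$ as a
left module by setting $gm=mg^{-1}$. By (D1), the map
$x\otimes m\otimes y\mapsto m\otimes(x^*\otimes y)$ is a natural isomorphism
\[
\Phi_G(M)\cong M\otimes_{kG}V.
\]
Indeed, it carries the defining relations of one side to those of the other. If
$M\subset M'$, then $M\ls G\subset M'\ls G$. Since $\mu_G$ is natural and
injective, the map $\Phi_G(M)\to\Phi_G(M')$ is injective. Thus $-\otimes_{kG}V$
preserves injections.\hfill$\Box$

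\section{Squaring cocycles}\label{sec:square}

Here we prove Theorems~\ref{square} and~\ref{main}. We keep the assumptions on
$G$ from Section~\ref{sec:flat}. From now on $k=\F_2$ and $D=D_{\F_2G}$.

\subsection{Comparison with $\ell^2$-Betti numbers}

The following inequality is well known. We include a short argument.

\begin{lemma}\label{compare}
If $C_*$ is a chain complex of finitely generated free $\Z G$-modules, then
$b_i^{(2)}(C_*)\le\dim_DH_i(D\otimes_{\Z G}C_*)$ for all $i$.
\end{lemma}

\noindent{\it Proof.} By (D2), it suffices to show that a square matrix $A$ over
$\Z G$ which is invertible over $D$ is also invertible over $D_{\Q G}$. Let
$\mathcal O=\varprojlim_r(\Z/2^r)\ls G$. This ring is $2$-adically complete and
has no $2$-torsion, and $\mathcal O/2\mathcal O=\F_2\ls G$ is a division ring.
Hence $\mathcal O[1/2]$ is a division ring containing $\Q G$. The matrix $A$ is
invertible over $\mathcal O/2\mathcal O$, so it is invertible over $\mathcal O$.
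We conclude by (D3).\hfill$\Box$

\subsection{The diagonal argument}

Let $Y\to X$ be a regular $G$-covering of a finite simplicial complex. We do not
require $X$ or $Y$ to be connected. Put $C_*=C_*(Y;k)$. For a left $kG$-module
$A$, we write $C^*(A)={\rm Hom}_{kG}(C_*,A)$ and $H^*(A)=H^*(X;A)$.

Let $\tau$ be the involution of $V$ exchanging the two factors. It commutes with
$G$, so $V^\tau=\ker(1+\tau)$ and $B=(1+\tau)V$ are submodules of $V$. Choose a
basis $(e_a)$ of $D$ over $\F_2$. The elements $e_a\otimes e_a$, together with
the elements $e_a\otimes e_b+e_b\otimes e_a$ for $a\ne b$, form a basis of
$V^\tau$, and those of the second kind span $B$. The linear map
$\varphi\colon V^\tau\to D$ with kernel $B$ and $\varphi(e_a\otimes e_a)=e_a$
satisfies $\varphi(d\otimes d)=d$ for all $d\in D$. It is equivariant, because
the elements $d\otimes d$ span $V^\tau$. We thus have exact sequences of
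$kG$-modules
\begin{equation}\label{seq}
0\to V^\tau\to V\xrightarrow{1+\tau}B\to0,\qquad\qquad
0\to B\to V^\tau\xrightarrow{\ \varphi\ }D\to0.
\end{equation}

\begin{lemma}\label{lift}
If $H^m(V)=0$ for $i<m\le2i$, then $\varphi_*\colon H^i(V^\tau)\to H^i(D)$ is
surjective.
\end{lemma}

\noindent{\it Proof.} Order the vertices of $X$. This orders the vertices of each
simplex of $Y$ in a $G$-invariant way. Steenrod's cup-$r$ construction \cite{St}
gives equivariant maps $\Delta_r\colon C_*\to C_*\otimes_kC_*$ of degree $r\ge0$
such that
\[
\partial\Delta_r+\Delta_r\partial=(1+T)\Delta_{r-1},\qquad
\Delta_r(\rho)=\rho\otimes\rho\ \text{ for every $r$-simplex $\rho$}.
\]
Here $T$ exchanges the factors and $\Delta_{-1}=0$.

Let $x\in C^i(D)$ be a cocycle and put
$u_r=(x\otimes x)\circ\Delta_r\in C^{2i-r}(V)$. We have
$(x\otimes x)\circ\partial=0$ and $(x\otimes x)\circ T=\tau\circ(x\otimes x)$.
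Therefore
\[
\delta u_r=(1+\tau)u_{r-1},\qquad u_i(\rho)=x(\rho)\otimes x(\rho).
\]
Starting from $y_{-1}=0$, we construct cochains $y_r\in C^{2i-r-1}(V)$ for
$0\le r<i$ such that $\delta y_r=w_r$, where
\[
w_r=u_r+(1+\tau)y_{r-1}.
\]
The cochain $w_0=u_0$ is a cocycle. If $1\le r\le i$ and $y_{r-1}$ has been
constructed, then
\[
\delta w_r=(1+\tau)(u_{r-1}+w_{r-1})=(1+\tau)^2y_{r-2}=0 .
\]
For $r<i$, the degree $2i-r$ of $w_r$ lies in $(i,2i]$. So $w_r$ is a coboundary
and $y_r$ exists. Finally, $w_i=u_i+(1+\tau)y_{i-1}$ is a cocycle of degree $i$
with values in $V^\tau$, and $\varphi\circ w_i=x$.\hfill$\Box$

\medskip
\noindent{\it Proof of Theorem \ref{square}.} We show by induction on $i\le j$
that
\[
H^i(V^\tau)=H^i(D)=H^i(B)=0.
\]
This is trivial for $i=-1$. Assume it for $i-1$. The first sequence in
\eqref{seq} gives an exact sequence $H^{i-1}(B)\to H^i(V^\tau)\to H^i(V)$, so
$H^i(V^\tau)=0$. Lemma~\ref{lift} then gives $H^i(D)=0$. The second sequence in
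\eqref{seq} gives an exact sequence $H^{i-1}(D)\to H^i(B)\to H^i(V^\tau)$, so
$H^i(B)=0$.\hfill$\Box$

\medskip
Combining this with flatness yields the statement used in all the applications.

\begin{prop}\label{key}
If $H_c^i(Y;\F_2)=0$ for all $i\le2j$, then $H^i(X;D)=0$ and $b_i^{(2)}(Y;G)=0$
for all $i\le j$.
\end{prop}

\noindent{\it Proof.} The modules $C_i$ are finitely generated and free. Hence
$C^*(V)=C^*(kG)\otimes_{kG}V$, and $C^*(kG)$ is the complex of compactly
supported cochains of $Y$ \cite[\S VIII.7]{Br}. By Theorem~\ref{flat},
\[
H^i(X;V)\cong H^i_c(Y;\F_2)\otimes_{kG}V .
\]
This vanishes for $i\le2j$, so Theorem~\ref{square} gives $H^i(X;D)=0$ for
$i\le j$. The $D$-vector space $H^i(X;D)$ is dual to $H_i(D\otimes_{kG}C_*)$, and
Lemma~\ref{compare} completes the proof.\hfill$\Box$

\medskip
\noindent{\it Proof of Theorem \ref{main}.} Passing to a finite index subgroup
multiplies the $\ell^2$-Betti numbers by the index and does not affect
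$H_c^*(Y;\F_2)$. We may thus assume that $G$ is residually torsion-free
nilpotent. After subdividing, $Y/G$ is a finite simplicial complex, and
Proposition~\ref{key} applies.\hfill$\Box$

\section{Coned-off manifolds}\label{sec:cones}

We now prove Theorem~\ref{pseudo}. We apply Proposition~\ref{key} to the
complement of the singular set, with the covering induced by the universal cover
of the pseudomanifold. This covering space is usually not contractible, but its
compactly supported cohomology is easy to control.

\subsection{Removing the singular set}

Let $P$ be a finite connected aspherical simplicial complex whose fundamental
group $G$ is virtually residually torsion-free nilpotent. Let $S\subset P$ be a
subcomplex such that $P-S$ is a topological $n$-manifold without boundary. Let
$X$ be the subcomplex of the barycentric subdivision of $P$ spanned by the
vertices outside $S$. It is a deformation retract of $P-S$. We write
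$\widetilde S$ and $Y$ for the preimages of $S$ and $X$ in the universal cover
$\widetilde P$.

\begin{prop}\label{sing}
Let $s\ge0$ be such that $H_i(\widetilde S;\F_2)=0$ for all $i>s$. Then
\[
b_i^{(2)}(Y;G)=0\ \text{ if }\ 2i\le n-s-2,\qquad
b_m^{(2)}(\widetilde P,\widetilde S;G)=0\ \text{ if }\ 2m\ge n+s+2.
\]
\end{prop}

One can always take $s=\dim S$ when $S$ is non-empty. One can take $s=0$ when the
components of $S$ are aspherical and $\pi_1$-injective.

\medskip
\noindent{\it Proof.} After passing to a finite cover, we may assume that $G$ is
residually torsion-free nilpotent. Let $A$ be an $\F_2G$-module, viewed as a
local system on $P$. Poincar\'e--Lefschetz duality for the manifold $P-S$, which
needs no orientation in characteristic $2$, gives
\begin{equation}\label{dual}
H^i(X;A)\cong H_{n-i}(P,S;A).
\end{equation}
For $A=\F_2G$ this reads
$H_c^i(Y;\F_2)\cong H_{n-i}(\widetilde P,\widetilde S;\F_2)$. Since
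$\widetilde P$ is contractible, the right-hand side vanishes when $n-i\ge s+2$.
By Proposition~\ref{key}, we get $H^i(X;D)=0$ and $b_i^{(2)}(Y;G)=0$ whenever
$2i\le n-s-2$.

Now take $A=D$ in \eqref{dual} and put $m=n-i$. We obtain $H_m(P,S;D)=0$ for
$2m\ge n+s+2$. By (D1), this group is the $m$-th homology of
$D\otimes_{\Z G}C_*(\widetilde P,\widetilde S)$. The second assertion follows
from Lemma~\ref{compare}.\hfill$\Box$

\subsection{Isolated singularities}

\noindent{\it Proof of Theorem \ref{pseudo}.} Here $S$ is finite, so
Proposition~\ref{sing} applies with $s=0$. The condition $m>\lceil n/2\rceil$ is
equivalent to $2m\ge n+2$. It implies $m\ge2$, and therefore
$b_m^{(2)}(P)=b_m^{(2)}(\widetilde P,\widetilde S;G)=0$. This proves (1).

The complex $P$ is obtained from $X$ by attaching a cone along a copy of $L_v$
for each $v\in S$. The group $G$ permutes the lifts of these cones freely. Hence
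\[
b_i^{(2)}(\widetilde P,Y;G)=\sum_{v\in S}\widetilde\beta_{i-1}(L_v).
\]
If $2i\le n-2$, then $b_i^{(2)}(Y;G)=b_{i-1}^{(2)}(Y;G)=0$. The exact sequence of
the pair $(\widetilde P,Y)$ gives (2).\hfill$\Box$

\medskip
We spell out the case of the groups studied in \cite{DO}.

\begin{cor}
Let $L$ be a flag triangulation of a closed $(n-1)$-manifold, $n\ge2$, and let
$W_L$ be the associated right-angled Coxeter group. Then $b_i^{(2)}(W_L)=0$ for
$i>\lceil n/2\rceil$, and $b_i^{(2)}(W_L)=\widetilde\beta_{i-1}(L)$ for
$2i\le n-2$.
\end{cor}

\noindent{\it Proof.} Let $N$ be the number of vertices of $L$. The commutator
subgroup of $W_L$ has index $2^N$ and acts freely on the Davis complex. The
quotient $P$ is a compact aspherical special cube complex with $2^N$ vertices,
each with link $L$. It is an $n$-manifold away from these vertices. Apply
Theorem~\ref{pseudo} to a triangulation of $P$ and divide by $2^N$.\hfill$\Box$

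\section{Groups that are acyclic at infinity}\label{sec:groups}

It remains to deduce the two group-theoretic corollaries.

\medskip
\noindent{\it Proof of Corollary \ref{groups}.} Since $G$ is of type
$\mathscr F_{2j+1}$, it acts freely and cocompactly on a $2j$-connected
simplicial complex $Y$. For $i\le2j$ we have $H^i_c(Y;\F_2)=H^i(G;\F_2G)$ and
$b_i^{(2)}(Y;G)=b_i^{(2)}(G)$. The first assertion thus follows from
Theorem~\ref{main}.

A finitely presented duality group of dimension $d$ is of type
$\mathscr F_\infty$. Moreover $H^*(G;\Z G)$ is torsion-free and concentrated in
degree $d$ \cite[\S VIII.10]{Br}. So $H^i(G;\F_2G)=0$ for $i<d$, and the first
assertion applies to every $j<d/2$.\hfill$\Box$

\medskip
\noindent{\it Proof of Corollary \ref{fibring}.} The group $G$ is of type
$\mathscr F_\infty$ and is virtually special \cite{Ag13}. It is therefore
virtually residually torsion-free nilpotent, and also virtually RFRS \cite{Ag08}.
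By Bestvina and Mess \cite{BM}, $H^i(G;\F_2G)$ is the reduced \v Cech cohomology
of $\partial G$ in degree $i-1$. So it vanishes for $i\le2j$, and
Corollary~\ref{groups} gives $b_i^{(2)}(G)=0$ for $i\le j$.

Fisher's theorem \cite{Fi}, which is due to Kielak \cite{Ki} for $j=1$, states
that a virtually RFRS group of type ${\rm FP}_j(\Q)$ whose $\ell^2$-Betti numbers
vanish up to degree $j$ has a finite index subgroup mapping onto $\Z$ with kernel
of type ${\rm FP}_j(\Q)$. This concludes the proof, since type ${\rm FP}_1(\Q)$
is equivalent to finite generation.\hfill$\Box$

\medskip
For example, if $\partial G$ is the $d$-dimensional Menger compactum with
$d\ge2$, the corollary applies with $j=\lfloor d/2\rfloor$. The range $2j-1$ is
optimal for every $j$. Indeed, a cubulated cocompact lattice in
${\rm PO}(2j,1)$ has boundary $S^{2j-1}$ and non-zero $j$-th $\ell^2$-Betti
number. By the converse part of Fisher's theorem, none of its finite index
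subgroups maps onto $\Z$ with kernel of type ${\rm FP}_j(\Q)$.

\end{document}
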